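\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}

\theoremstyle{definition}
\newtheorem{nota}[thm]{Notation}

\theoremstyle{remark}
\newtheorem{Rk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ddiv}{\operatorname{div}}

\begin{document}

\title{Diophantine definitions of the constants in finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rational numbers were known to form a Diophantine subset of $\QQ(t)$
only under conjectures about elliptic surfaces. We prove this
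unconditionally. More generally, in every finitely generated field of
characteristic zero the algebraic numbers have an existential definition
without parameters, and $\ZZ$ is Diophantine in every such field which is
not a number field. The definition asks for points on some twists of an
elliptic curve. Over $\QQ$ these come from Heegner points and linear
patterns in the primes. Over a function field they are excluded because the
twists become constant at a $p$-adic Gauss valuation.
\end{abstract}

\maketitle

\section{Introduction}

An old problem asks whether $\QQ$ is a Diophantine subset of the rational
function field $\QQ(t)$, that is, whether the constants can be singled out
by an existential formula in the language of rings. See~\cite{GFP} for its
history.

With $\CC$ in place of $\QQ$ there is no difficulty. A curve of positive
genus has only constant points over $\CC(t)$, and every complex number is a
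coordinate of such a point. Koenigsmann~\cite{Koe} extended this argument to
large fields of constants. Over $\QQ$ it produces only a sparse set of
constants, since a curve of positive genus has few rational points.

Sparse sets suffice for some purposes. Poonen~\cite{Poo} used them to give
one first-order formula defining the constants in all finitely generated
fields, and he showed that no single existential formula can do so.
Denef~\cite{Den}, Kim and Roush~\cite{KR}, Moret-Bailly~\cite{MB} and
Eisentr\"ager~\cite{Eis} used them in their work on Hilbert's tenth problem
for function fields. Over a number field of constants their method gives a
Diophantine \emph{model} of $\ZZ$, but not a Diophantine definition of the
subset $\ZZ$. For function fields of curves over number fields, Becher,
Daans and Dittmann~\cite{BDD} showed that the valuation rings containing
the constants are Diophantine. On the problem itself, the best result known
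to us is that of Garcia-Fritz and Pasten~\cite{GFP}, who proved that $\QQ$
is Diophantine in $\QQ(t)$ assuming two conjectures on elliptic surfaces.

We solve the problem unconditionally, and for every finitely generated
field $K$ of characteristic zero. Theorem~\ref{thm:constants} says that the
field $k$ of algebraic numbers in $K$ is defined by an existential formula
without parameters. Theorem~\ref{thm:integers} says that if $K \neq k$,
then $\ZZ$ is Diophantine in $K$, and so is every computably enumerable
subset of $k^n$. For $\QQ(t)$ the definition rests on the four equations
\[
u_j^4 - (m+2jn)^2 = (m + (2j+5)n)\,v_j^2 \qquad (j = 1,2,3,4) \text{ .}
\]
If they have a solution in $\QQ(t)$ with $n \neq 0$, then $m/n$ is constant.
On the other hand, every even integer is the difference of two ratios $m/n$
arising from solutions in $\QQ$.

Our starting point is a construction which Scanlon records
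in~\cite[Section 3]{Sca}, having learned it from Pheidas. A point of a
constant elliptic curve $E$ over the function field of a curve $Z$ is a
morphism $Z \to E$, and a formula can extract geometric information about
such morphisms by examining the group of points modulo $2$. In~\cite{Sca}
this defines arithmetic subsets of $\CC$ inside $\CC(t)$. We apply it in a
residue field. The equations above are $2$-coverings of quadratic twists of
$y^2 = x^3 - x$. These twists are not constant in characteristic zero, which
leaves room for many rational points. They become constant modulo $5$. There
a point is a morphism to a fixed elliptic curve, its class modulo $2$ must
be unramified, and the Riemann--Hurwitz formula forces $m/n$ to be constant.

Several other ideas are borrowed. Garcia-Fritz and Pasten also look for
families of genus one curves with many rational points and few rational
curves. Ulmer~\cite{Ulm} used degeneration to exclude rational curves from
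very general elliptic surfaces over $\CC$. Linear patterns in the primes
were used to find rational points in families by Harpaz, Skorobogatov and
Wittenberg~\cite{HSW}, and to control descents for Hilbert's tenth problem
by Koymans and Pagano~\cite{KP}. Our passage from the constants to $\ZZ$
follows Denef and Kim--Roush.

Section~\ref{sec:background} states the results we quote on congruent
numbers, primes and valuations. In Section~\ref{sec:curves} we study one
family of quartic curves, first over $\QQ$ and then over valued function
fields. The constants are defined in Section~\ref{sec:constants} and the
integers in Section~\ref{sec:integers}. Section~\ref{sec:questions} raises
some questions which our method leaves open.

\section{Some background on congruent numbers, primes and valuations}
\label{sec:background}

\begin{nota}
A subset of $K^n$ is \emph{Diophantine} in the field $K$ if it is defined by
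an existential formula in the language of rings, with parameters from $K$
unless we say otherwise. For a formula $\phi(x)$ we write $\phi(K)$ for the
set it defines. The \emph{field of constants} of a finitely generated field
of characteristic zero is the algebraic closure of $\QQ$ in it. It is a
number field.
\end{nota}

\begin{nota}
For a positive integer $d$, let $E_d$ and $E'_d$ be the elliptic curves
\[
E_d \colon y^2 = x^3 - d^2 x \qquad \text{and} \qquad
E'_d \colon y^2 = x^3 + 4d^2 x \text{ .}
\]
For a curve $y^2 = x^3 + Bx$ with $B$ a nonzero integer, let $\alpha$ be the
map from its rational points to $\QQ^\times/\QQ^{\times 2}$ which sends $O$
to $1$, sends $(0,0)$ to $B$, and sends any other point $(x,y)$ to $x$.
\end{nota}

Descent by $2$-isogeny takes the following form~\cite[Chapter III]{ST}.

\begin{fact}
\label{fact:descent}
The map $\alpha$ is a homomorphism. Its image lies in the subgroup generated
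by $-1$ and the primes dividing $B$. Moreover,
\[
2^{2+\operatorname{rk} E_d(\QQ)} =
|\alpha(E_d(\QQ))| \cdot |\alpha(E'_d(\QQ))| \text{ .}
\]
\end{fact}

Descent only bounds the rank from above. The lower bound we need was proved
by Monsky~\cite{Mon} by means of Heegner points.

\begin{fact}
\label{fact:monsky}
If $\ell \equiv 3 \pmod 8$ and $\ell' \equiv 7 \pmod 8$ are primes, then
$\ell\ell'$ is a congruent number. That is, $E_{\ell\ell'}(\QQ)$ has
positive rank.
\end{fact}

The next statement is a case of~\cite[Corollary 1.9]{GT}, whose hypotheses
were established by Green, Tao and Ziegler~\cite{GT2,GTZ}.

\begin{fact}
\label{fact:primes}
Let $\psi_1, \ldots, \psi_N \in \ZZ[X,Y]$ have degree one. Suppose that
\begin{itemize}
\item no two of their linear parts are proportional,
\item their linear parts are all positive at some point of $\ZZ^2$, and
\item for every prime there is a point of $\ZZ^2$ at which no $\psi_i$ is
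divisible by that prime.
\end{itemize}
Then there is a point of $\ZZ^2$ at which every $\psi_i$ takes a positive
prime value.
\end{fact}

\begin{nota}
For a valuation $w$ we write $\OO_w$ and $\mm_w$ for its ring and maximal
ideal, and $\bar{a}$ for the residue of $a \in \OO_w$. Let $\CC_p$ be the
completion of an algebraic closure of $\QQ_p$. The \emph{Gauss valuation} on
$\CC_p(s)$ assigns to a polynomial in $s$ the least valuation of its
coefficients. Its value group is that of $\CC_p$, which is divisible, and
its residue field is $\overline{\FF}_p(\bar{s})$ with $\bar{s}$
transcendental.
\end{nota}

Reduction does not increase the genus. See~\cite{GMP}, or the genus formula
coming from semistable reduction in~\cite{BPR}.

\begin{fact}
\label{fact:genus}
Let $F$ be the function field of a curve of genus $g$ over $\CC_p$, let
$s \in F$ be nonconstant, and let $w$ be an extension to $F$ of the Gauss
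valuation on $\CC_p(s)$. Then $w(F^\times) = w(\CC_p^\times)$, and the
residue field of $w$ is a finite extension of $\overline{\FF}_p(\bar{s})$ of
genus at most $g$.
\end{fact}

\section{Some curves of genus one over $\QQ$ and over function fields}
\label{sec:curves}

\begin{nota}
For elements $a$ and $b$ of a field, let $C_{a,b}$ be the affine curve
\[
u^4 - a^2 = b v^2 \text{ .}
\]
A point $(u,v)$ on it gives the point $(bu^2, b^2uv)$ on
$y^2 = x^3 - (ab)^2x$. The substitution
$(u,v) \mapsto (\lambda u, \lambda v)$ identifies $C_{a,b}$ with
$C_{\lambda^2 a, \lambda^2 b}$ for any $\lambda \neq 0$.
\end{nota}

We begin with the existence of rational points.

\begin{prop}
\label{prop:points}
If $\ell \equiv 3 \pmod 8$ and $\ell' \equiv 7 \pmod 8$ are primes, then
$C_{\ell,\ell'}(\QQ) \neq \varnothing$.
\end{prop}

\begin{proof}
Put $d = \ell\ell'$. We first show that $\alpha$ is trivial on $E'_d(\QQ)$.
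It is trivial at $O$ and at $(0,0)$. For any other point $(x,y)$, the
equation $y^2 = x(x^2+4d^2)$ shows that $x$ has the same square class as
$x^2 + (2d)^2$. A nonzero sum of two rational squares is positive and has
even order at every prime congruent to $3$ modulo $4$. By
Fact~\ref{fact:descent}, the class of $x$ is therefore $1$ or $2$. Since $x$
has even order at $\ell$ and $2d$ has order one, the squares $x^2$ and
$(2d)^2$ have different orders at $\ell$. Their sum is thus a square in
$\QQ_\ell$. As $2$ is not a square in $\QQ_\ell$, the class of $x$ is $1$.

Facts~\ref{fact:descent} and~\ref{fact:monsky} now give
$|\alpha(E_d(\QQ))| \geq 8$. This image lies in the group generated by $-1$,
$\ell$ and $\ell'$, which has order $8$, so it contains $\ell'$. The points
$O$ and $(0,0)$ map to $1$ and $-1$. Hence there is a point
$(x,y) \in E_d(\QQ)$ with $x = \ell' u^2$ for some $u \in \QQ^\times$. Then
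$y^2 = \ell'^3 u^2 (u^4 - \ell^2)$, and $(u, y/(\ell'^2u))$ lies on
$C_{\ell,\ell'}$.
\end{proof}

For example, $2^4 - 3^2 = 7$, and $(24/13)^4 - 3^2 = 23 \cdot (57/169)^2$.

When $a = b$ the twisting parameter $ab$ is a square, so we may regard
points as morphisms to a constant curve, as in~\cite{Sca}. Call a divisor
\emph{even} if all of its coefficients are even.

\begin{lem}
\label{lem:constant}
Let $\kappa$ be the function field of a smooth projective curve $Z$ over an
algebraically closed field of characteristic different from $2$, and let
$a \in \kappa^\times$. If $C_{a,a}(\kappa) \neq \varnothing$, then
$\ddiv(a)$ is even.
\end{lem}

\begin{proof}
Let $(u,v)$ be a point. If $u = 0$, then $a = -v^2$ and we are done.
Otherwise $(u^2/a, uv/a)$ is a $\kappa$-point of the constant elliptic curve
$E \colon y^2 = x^3 - x$. It defines a morphism $\varphi \colon Z \to E$
with $x \circ \varphi = u^2/a \neq 0$. If $\varphi$ is constant, then
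$\ddiv(x \circ \varphi) = 0$. If it is not, then
$\ddiv(x \circ \varphi) = 2\varphi^*([(0,0)] - [O])$. In both cases
$\ddiv(a) = 2\ddiv(u) - \ddiv(x \circ \varphi)$ is even.
\end{proof}

It is enough for $a$ and $b$ to agree in a residue field.

\begin{prop}
\label{prop:reduction}
Let $(F,w)$ be a valued field whose residue field $\kappa$ is as in
Lemma~\ref{lem:constant}. Let $a, b \in \OO_w^\times$ satisfy
$\bar{a} = \bar{b}$. If $C_{a,b}(F) \neq \varnothing$, then
$\ddiv(\bar{a})$ is even.
\end{prop}

\begin{proof}
Let $(u,v)$ be a point. If $w(u) \geq 0$, then $w(v) \geq 0$ as well, and
Lemma~\ref{lem:constant} applies to the point $(\bar{u},\bar{v})$ of
$C_{\bar{a},\bar{a}}$. If $w(u) < 0$, then $b(v/u^2)^2 = 1 - a^2/u^4$ is a
unit with residue $1$. So $v/u^2$ is a unit and $\bar{a} = \bar{b}$ is a
square.
\end{proof}

\begin{Rk}
Geometrically, the family $C_{a,b}$ acquires a double fibre when a zero of
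$a$ collides with a zero of $b$. Double fibres restrict rational curves, but
they also restrict rational points~\cite{CSS}. We shall make the zeros
collide modulo a single prime $p$. This obstructs curves, because every
nonconstant function has nonconstant reduction at some valuation above $p$.
It does not interfere with Proposition~\ref{prop:points}.
\end{Rk}

\section{Diophantine definability of the constants}
\label{sec:constants}

\begin{nota}
\label{nota:formulas}
Given an integer $g \geq 0$, put $r = 2g+4$ and let $p$ be the least prime
greater than $r$. Let $\theta_g(m,n)$ be the existential formula saying that
$n$ is invertible and that each of the curves
\[
C_{m+2jn,\; m+(2j+p)n} \qquad (1 \leq j \leq r)
\]
has a point. Let $\delta_g(x)$ be the formula
\[
\exists m \, \exists n \;
\bigl( \theta_g(m,n) \land \theta_g(m+2xn,\,n) \bigr) \text{ .}
\]
Both formulas are existential and have no parameters.
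\end{nota}

\begin{prop}
\label{prop:complete}
We have $\ZZ \subseteq \delta_g(\QQ)$ for every $g$.
\end{prop}

\begin{proof}
Fix $q \in \ZZ$. Let $\Gamma$ be the finite set consisting of the even
integers $2j$ and $2j+2q$ and the odd integers $2j+p$ and $2j+2q+p$, for
$1 \leq j \leq r$. For $\gamma \in \Gamma$ put
\[
\psi_\gamma(X,Y) = (8X+3) + \gamma(8Y+4) \text{ .}
\]
The linear parts $8X + 8\gamma Y$ are pairwise nonproportional, and they are
positive at $(1,0)$. All values of $\psi_\gamma$ are odd. Modulo any odd
prime we can solve $8X+3 \equiv 1$ and $8Y+4 \equiv 0$, and then every
$\psi_\gamma$ is congruent to $1$.

By Fact~\ref{fact:primes}, there are integers $m \equiv 3 \pmod 8$ and
$n \equiv 4 \pmod 8$ for which $m + \gamma n$ is prime for all
$\gamma \in \Gamma$. This prime is congruent to $3$ modulo $8$ when $\gamma$
is even, and to $7$ when $\gamma$ is odd. Proposition~\ref{prop:points}
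therefore gives a rational point on every curve mentioned in
$\theta_g(m,n)$ and in $\theta_g(m+2qn,n)$.
\end{proof}

\begin{prop}
\label{prop:sound}
Let $F$ be the function field of a curve of genus at most $g$ over an
algebraically closed field $\Omega$ of characteristic zero. If
$F \models \theta_g(m,n)$, then $m/n \in \Omega$. Consequently,
$\delta_g(F) \subseteq \Omega$.
\end{prop}

\begin{proof}
Suppose that $s = m/n$ is not constant. The curve and the finitely many
functions involved are defined over an algebraically closed subfield of
finite transcendence degree, and such a field embeds in $\CC_p$. Extending
the constants preserves the genus and keeps $s$ nonconstant. So we may
assume that $\Omega = \CC_p$.

Extend the Gauss valuation on $\CC_p(s)$ to a valuation $w$ on $F$. By
Fact~\ref{fact:genus}, its residue field $\kappa$ is the function field of a
smooth projective curve $Z$ over $\overline{\FF}_p$ of genus at most $g$.
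The same fact gives $\lambda \in \CC_p^\times$ with $w(\lambda^2 n) = 0$.
Replacing $(m,n)$ by $(\lambda^2 m, \lambda^2 n)$ preserves both $s$ and
$\theta_g$, so we may assume that $n$ is a unit.

For each $j$, the elements $m+2jn = n(s+2j)$ and $m+(2j+p)n = n(s+2j+p)$ are
units with the same residue $\bar{n}(\bar{s}+2j)$. By
Proposition~\ref{prop:reduction}, this residue has an even divisor. Hence so
does
\[
\frac{\bar{s}+2i}{\bar{s}+2j} \qquad (1 \leq i, j \leq r) \text{ .}
\]
Since $p > r$, the elements $2, 4, \ldots, 2r$ are distinct in $\FF_p$. For
$i \neq j$ the zeros of the displayed function are thus the zeros of
$\bar{s}+2i$, with the same multiplicities. So every zero of $\bar{s}+2i$
has even multiplicity.

Write $\bar{s} = h^{p^e}$, where $h \in \kappa$ is not a $p^\text{th}$
power. The morphism $h \colon Z \to \mathbb{P}^1$ is separable; let $D$ be
its degree. We have $\bar{s}+2i = (h+2i)^{p^e}$ and $p$ is odd, so every
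zero of $h+2i$ has even multiplicity. In particular $D \geq 2$. Each of the
$r$ fibres $h^{-1}(-2i)$ has at most $D/2$ points, and so contributes at
least $D/2$ to the degree of the ramification divisor. The
Riemann--Hurwitz formula gives
\[
2g - 2 \;\geq\; -2D + \frac{rD}{2} \;=\; gD \;\geq\; 2g \text{ ,}
\]
which is absurd.

Finally, if $m$ and $n$ witness $\delta_g(x)$, then both $m/n$ and
$m/n + 2x$ are constant. Hence $x$ is constant.
\end{proof}

Higher dimensions are handled by restricting to curves.

\begin{prop}
\label{prop:sandwich}
Let $K$ be a finitely generated extension of a field $k$ of characteristic
zero, with $k$ algebraically closed in $K$. Then there is some $g$ for which
\[
\ZZ \subseteq \delta_g(K) \subseteq k \text{ .}
\]
If $K/k$ is purely transcendental, then we may take $g = 0$.
\end{prop}

\begin{proof}
The first inclusion follows from Proposition~\ref{prop:complete}, because
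$\delta_g$ is existential. For the second we may assume that $K \neq k$. Let
$\Omega$ be an algebraic closure of $k$. Then $K \otimes_k \Omega$ is the
function field of a normal projective variety $V \subseteq
\mathbb{P}^N_\Omega$ of some dimension $e \geq 1$. By Bertini's theorems,
the intersection of $V$ with $e-1$ general hyperplanes is a smooth
irreducible curve. Let $g$ be its genus. In the purely transcendental case
we take $V = \mathbb{P}^e$, so that $g = 0$.

Suppose that $x \in \delta_g(K) \smallsetminus k$, so that $x$ is a
nonconstant function on $V$. Choose witnesses for all the quantifiers of
$\delta_g(x)$, including the inverse of $n$. A general curve $Z$ as above
meets the open set on which $x$ and these witnesses are regular. It also
passes through a general pair of points of $V$, so $x$ is not constant on
it. Restricting to $Z$, we obtain a nonconstant element of
$\delta_g(\Omega(Z))$. This contradicts Proposition~\ref{prop:sound}.
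\end{proof}

\begin{thm}
\label{thm:constants}
In every finitely generated field of characteristic zero, the field of
constants is defined by an existential formula without parameters. In
particular, $\QQ$ is Diophantine in $\QQ(t)$.
\end{thm}

\begin{proof}
Let $K$ be the field and $k$ its field of constants. Choose $g$ as in
Proposition~\ref{prop:sandwich}. Let $\mu \in \ZZ[T]$ be an irreducible
polynomial of degree $N = [k:\QQ]$ with a root generating $k$. Consider the
set of $x \in K$ for which there are $\xi \in K$ and
$c_0, \ldots, c_N \in \delta_g(K)$ with
\[
\mu(\xi) = 0, \qquad c_N \neq 0, \qquad
c_N x = c_0 + c_1 \xi + \cdots + c_{N-1}\xi^{N-1} \text{ .}
\]
This set is existentially definable without parameters. It is contained in
$k$, because $\xi$ and the $c_i$ lie in $k$. It contains $k$, because the
$c_i$ may be arbitrary integers with $c_N \neq 0$.
\end{proof}

The construction also has a purely geometric reading.

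\begin{cor}
For each $g \geq 0$ there are an affine scheme $W$ of finite type over $\QQ$
and a morphism $W \to \mathbb{A}^1$ which maps $W(\QQ)$ onto $\QQ$, but is
constant on every irreducible curve of geometric genus at most $g$ in
$W_\CC$.
\end{cor}

\begin{proof}
Let $W$ be defined by the equations occurring in $\delta_g(x_1)$ and
$\delta_g(x_2)$, in disjoint sets of variables, together with $x_2x_3 = 1$.
Take the morphism $x_1x_3$, and apply Propositions~\ref{prop:complete}
and~\ref{prop:sound}.
\end{proof}

\section{Diophantine definability of $\ZZ$}
\label{sec:integers}

In this section $K$ is a finitely generated field of characteristic zero
which differs from its field of constants $k$. Following Denef~\cite{Den},
we use an elliptic curve to produce functions whose residues at a valuation
are integers. Theorem~\ref{thm:constants} lets us pass from such a function
to the constant having the same residue.

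\begin{nota}
Let $\nu$ be the order of vanishing along a prime divisor of a normal
$k$-variety with function field $K$. Choose $\pi \in K$ with
$\nu(\pi) = 1$. The residue field $k_\nu$ contains $k$ and is finitely
generated. By Cassels~\cite{Cas}, it embeds in $\QQ_p$ for infinitely many
primes $p$. Fix two such odd primes $p_1$ and $p_2$, and an integer $a$
which is a quadratic nonresidue modulo both.

Let $B$ be the quaternion algebra over $\QQ$ ramified exactly at $p_1$ and
$p_2$. It is split by $\QQ(\sqrt{a})$, so its norm form may be written as
\[
N_B = X_0^2 - aX_1^2 - bX_2^2 + abX_3^2
\]
with $b \in \QQ^\times$. This form is anisotropic over $k_\nu$, and $a$ is a
square neither in $k_\nu$ nor in $K$. For $x \in K$ put
$\tilde{x} = x/(1-ax^2)$, and let
\[
U := \{ x \in K : (\exists c \in k^\times)\;
1 + c\,\tilde{x}^2/\pi \text{ is a value of } N_B \text{ on } K^4 \}
\text{ .}
\]
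The set $U$ is Diophantine by Theorem~\ref{thm:constants}.
\end{nota}

The next lemma is a variant of the valuation test of Kim and
Roush~\cite{KR}.

\begin{lem}
\label{lem:valuation}
We have $U \cap \OO_\nu \subseteq \mm_\nu$ and
$\mm_\nu \cap \QQ(\pi) \subseteq U$.
\end{lem}

\begin{proof}
If $\nu(x) = 0$, then $\nu(\tilde{x}) = 0$, because $a$ is not a square in
$k_\nu$. So $\nu(1 + c\tilde{x}^2/\pi) = -1$ for every $c \in k^\times$. The
nonzero values of $N_B$ have even valuation, because $N_B$ is anisotropic
over $k_\nu$. Hence $x \notin U$.

Now let $x \in \QQ(\pi)$ vanish at $\pi = 0$, and put
$h = \tilde{x}^2/\pi$. Since $a$ is not a square in $\QQ$, the function
$\tilde{x}$ is regular at infinity. So $h$ is regular at $0$ and vanishes at
infinity.

For $p \in \{p_1,p_2\}$, let $S_p$ be the set of
$\beta \in \overline{\QQ}_p$ for which $a$ is not a square in
$\QQ_p(\beta)$. If $\beta \in S_p$, then $a$ is not a square in the residue
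field of $\QQ_p(\beta)$. Thus $|1 - a\xi^2|_p = \max(1,|\xi|_p^2)$ for all
$\xi \in \QQ_p(\beta)$. It follows that $\tilde{x}$ has no pole on $S_p$,
and that $|\tilde{x}|_p \leq 1$ there. The function $h$ is bounded on some
disc $|\beta|_p < \rho$, and it is bounded by $1/\rho$ on the rest of $S_p$.
Let $c$ be a power of $p_1p_2$ so high that $|ch|_p < 1$ on $S_p$ for both
primes. Then $f = 1 + ch$ has no zero or pole in $S_{p_1}$ or in $S_{p_2}$.

Let $P \in \QQ[\pi]$ be an irreducible polynomial at which $f$ has nonzero
order. Every completion of the number field $\QQ[\pi]/(P)$ above $p_1$ or
$p_2$ contains $\sqrt{a}$, and so splits $B$. The other completions split
$B$ as well. By the Hasse principle, $N_B$ is hyperbolic over
$\QQ[\pi]/(P)$.

The form $\langle 1,-f \rangle \otimes N_B$ therefore has trivial second
residue at every irreducible polynomial. By Milnor's exact
sequence~\cite[Theorem IX.3.1]{Lam}, its Witt class comes from $\QQ$. Since
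$f(\infty) = 1$, this class vanishes over $\QQ(\!(1/\pi)\!)$, and the Witt
group of $\QQ$ injects into that of $\QQ(\!(1/\pi)\!)$. So the class is
zero. Thus $fN_B \cong N_B$ over $\QQ(\pi)$, and $N_B$ represents $f$.
\end{proof}

\begin{prop}
\label{prop:lattice}
There is a Diophantine subset $\Lambda_0$ of $K$ which contains $2\ZZ$ and
is contained in a finitely generated additive subgroup of $k$.
\end{prop}

\begin{proof}
Put $t = 1/\pi$ and $L = K(\eta)$, where $\eta^2 = t^3 - t$. Since
$\nu(t^3-t) = -3$, this is a quadratic extension in which $\nu$ ramifies.
Let $w$ be the valuation above $\nu$, normalized so that $w(\pi) = 2$. Its
residue field is $k_\nu$, on which the nontrivial automorphism $\sigma$ of
$L/K$ acts trivially.

Let $E$ be the curve $y^2 = x^3 - x$, and let
$A = \{ Q \in E(L) : \sigma Q = -Q \}$. The nonzero elements of $A$ are the
points $(X,Y\eta)$ with $X, Y \in K$ and $(t^3-t)Y^2 = X^3 - X$. One of them
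is $P = (t,\eta)$. The group $A$ is finitely generated, by the
Mordell--Weil theorem for finitely generated fields~\cite[Chapter 6]{Lang}.

The reduction at $w$ of a point of $A$ equals its own negative. Hence $2A$
lies in the kernel of reduction, as does $P$. On that kernel the function
$z = x/y$, with $z(O) = 0$, takes values in $\mm_w$. It is additive modulo
$\mm_w^2$, by the formal group law. We have $w(z(P)) = 1$. So for
$Q \in 2A$ the element
\[
\lambda(Q) := z(Q)/z(P) \text{ ,}
\]
which is $X/(tY)$ when $Q = (X,Y\eta)$, belongs to $\OO_\nu$. Its residue
defines a homomorphism $2A \to k_\nu$ sending $2nP$ to $2n$. Let $\Lambda$
be the image of this homomorphism, a finitely generated group.

The set $\lambda(2A) \subseteq K$ is Diophantine, by the duplication
formula. By Theorem~\ref{thm:constants}, so is
\[
\Lambda_0 := \{ c \in k : (\exists Q \in 2A)\;
\lambda(Q) - c \in U \} \text{ .}
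\]
The first inclusion of Lemma~\ref{lem:valuation} gives
$\Lambda_0 \subseteq k \cap \Lambda$. For $n \in \ZZ$ we have
$\lambda(2nP) - 2n \in \mm_\nu \cap \QQ(\pi)$, so the second inclusion gives
$2n \in \Lambda_0$.
\end{proof}

When $k \neq \QQ$ we need one more result. Koymans and Pagano~\cite{KP} and
Alp\"oge, Bhargava, Ho and Shnidman~\cite{ABHS} proved that $\ZZ$ is
Diophantine in the ring of integers $\OO_k$ of every number field $k$.

\begin{thm}
\label{thm:integers}
Let $K$ be a finitely generated field of characteristic zero which is not a
number field, and let $k$ be its field of constants. Then $\ZZ$ is
Diophantine in $K$. A subset of $k^n$ is Diophantine in $K$ if and only if
it is computably enumerable.
\end{thm}

\begin{proof}
Take $\Lambda_0$ from Proposition~\ref{prop:lattice}, and choose $M \geq 1$
with $M\Lambda_0 \subseteq \OO_k$. Let $\omega_1, \ldots, \omega_N$ be an
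integral basis of $k$. The Diophantine set
$M\omega_1\Lambda_0 + \cdots + M\omega_N\Lambda_0$ lies between $2M\OO_k$
and $\OO_k$. So $\OO_k$ is a finite union of translates of it, and is
Diophantine in $K$. By the result just quoted, so is $\ZZ$.

Write the elements of $k$ as $(c_1\omega_1 + \cdots + c_N\omega_N)/c_0$ with
$c_i \in \ZZ$ and $c_0 \neq 0$. A computably enumerable subset of $k^n$
corresponds to a computably enumerable set of tuples of integers. The latter
is Diophantine in $\ZZ$ by the theorem of Davis, Putnam, Robinson and
Matiyasevich~\cite{Mat}, and hence in $K$. Conversely, $K$ is a computable
field, so any Diophantine subset of $k^n$ can be enumerated by searching for
witnesses.
\end{proof}

\section{Questions on other Diophantine subsets of function fields}
\label{sec:questions}

Proposition~\ref{prop:sound} holds over any field of constants of
characteristic zero. Our supply of points, on the other hand, is tied to
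$\QQ$. For this reason Proposition~\ref{prop:sandwich} leads to a definition
of $k$ only when $k$ is a number field.

\begin{question}
Is $k$ Diophantine in $k(t)$ for every algebraic extension $k$ of $\QQ$?
\end{question}

To follow the present proof one would need a version of
Proposition~\ref{prop:points} over number fields of unbounded degree. For
transcendental constants we do not know of any substitute for Heegner
points.

\begin{question}
Is $\QQ(t_1)$ Diophantine in $\QQ(t_1,t_2)$?
\end{question}

Theorem~\ref{thm:integers} describes the Diophantine sets of constants
completely. It also shows that the polynomials of any fixed degree form a
Diophantine subset of $\QQ(t)$. It gives no way to treat all degrees at
once.

\begin{question}
Is $\QQ[t]$ Diophantine in $\QQ(t)$? Is every computably enumerable subset
of $\QQ(t)$ Diophantine?
\end{question}

\end{document}
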